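\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand\RR{{\mathbb R}}
\newcommand\CC{{\mathbb C}}
\newcommand\HH{{\mathbb H}}
\newcommand\Gm{\Gamma}
\newcommand\gm{\gamma}
\newcommand\al{\alpha}
\newcommand\bt{\beta}
\newcommand\ld{\lambda}
\newcommand\e{\varepsilon}
\newcommand\ph{\varphi}
\newcommand\oh{\mathrm{O}}
\newcommand\SO{\mathrm{SO}}
\newcommand\K{{\mathcal K}}
\newcommand\A{{\mathcal A}}
\newcommand\B{{\mathcal B}}
\newcommand\rmrk[1]{\medskip\par\noindent\emph{#1. }}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Weighted length spectrum and cross ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the weighted form of marked length spectrum rigidity, known for
surfaces, for real hyperbolic manifolds of every dimension $n\geq3$.
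Suppose that smooth functions on the unit tangent bundles of a closed
hyperbolic manifold and of a homotopy equivalent closed negatively curved
manifold have the same integrals over corresponding closed geodesics. Then
the two manifolds are homothetic, unless these integrals define a
homomorphism on the fundamental group. We assume neither pinching of the
curvature nor positivity of the functions.
\end{abstract}

\maketitle

\section{Introduction}

Otal \cite{Ot90} and Croke \cite{Cr} showed that a negatively curved metric
on a closed surface is determined by its marked length spectrum, the
function that assigns to each element of the fundamental group the length of
the corresponding closed geodesic. For higher dimensions this is a
conjecture of Burns and Katok \cite{BK}. Hamenst\"adt \cite{Ha99} proved it
when one of the two metrics is locally symmetric, with use of the theorem of
Besson, Courtois and Gallot \cite{BCG}.

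One may replace length by the integral of an unknown function. Let $M$ be a
closed connected manifold with a smooth metric of negative sectional
curvature, and let $\Gm$ be its fundamental group. By a \emph{weight} we
mean a smooth real function $\ph$ on the unit tangent bundle $SM$. Its
\emph{periods} are
\begin{equation}
\Pi_\ph(\gm)=\int_{c_\gm}\ph(\dot c_\gm(t))\,dt\qquad(\gm\in\Gm),
\end{equation}
where $c_\gm$ is the closed geodesic in the free homotopy class of $\gm$,
and $\Pi_\ph(1)=0$. The weight $1$ gives the marked length spectrum. We call
$\ph$ \emph{degenerate} if $\Pi_\ph$ is a homomorphism. In that case the
periods are those of a closed one-form, and they carry no information on the
metric.

The question is whether the periods of a non-degenerate weight determine the
metric up to a constant factor. For surfaces it goes back to Khalil and
Lafont, and Gogolev and Rodriguez Hertz \cite{GRH1} gave a positive answer.
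Their proof recovers the multiplier of a closed orbit from the periods of
orbits that follow it for a long time. In higher dimensions a closed orbit
has many multipliers, and the slowest of them may hide the others in such
asymptotics. The rigidity results in \cite{GRH2} for higher dimensions
concern conjugacies of contact flows under a bunching condition. They do not
apply to a general weight, since a time change of a contact flow is in
general not a contact flow.

Here we answer the question in all dimensions when one of the manifolds is
real hyperbolic. As far as we know this has not been done in any dimension
$n\geq3$, even for metrics near the hyperbolic one.

\begin{thm}\label{thm-main}
Let $M_0$ be a closed real hyperbolic manifold of dimension $n\geq3$, let
$M$ be a closed negatively curved manifold, and identify their fundamental
groups by an isomorphism. Let $\ph_0$ be a non-degenerate weight on $SM_0$
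and $\ph$ a weight on $SM$, with
\begin{equation}\label{per}
\Pi_\ph(\gm)=\Pi_{\ph_0}(\gm)\qquad\text{for all }\gm\in\Gm.
\end{equation}
Then $M$ has constant curvature, and the isomorphism is induced by a
homothety $F:M\to M_0$.
\end{thm}

For weights that come from $M$ the weight is recovered as well.

\begin{cor}\label{cor}
Let $M_0$ and $M$ be as in the theorem.
\begin{enumerate}
\item[i)] Suppose that smooth functions $f_0\neq0$ on $M_0$ and $f$ on $M$
have the same periods. Then the isomorphism is induced by a homothety $F$,
and $f=c\,f_0\circ F$, where $c$ is the factor by which $F$ multiplies
lengths.
\item[ii)] Suppose that smooth one-forms $\theta_0$ on $M_0$ and $\theta$ on
$M$ have the same periods, and that $d\theta_0\neq0$. Then the isomorphism
is induced by a homothety $F$, and $\theta-F^*\theta_0$ is exact.
\end{enumerate}
\end{cor}

The periods in part ii) are the quasimorphisms of Barge and Ghys \cite{BG}.
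So a single non-zero class in $H^2_b(\Gm;\RR)$ obtained from an exact
two-form singles out the hyperbolic metric. For surfaces the dependence of
such bounded classes on the metric is studied in \cite{BG} and \cite{FrH}.

The case $\ph=\ph_0=1$ of the theorem is Hamenst\"adt's result for real
hyperbolic manifolds. We do not treat the other locally symmetric spaces, or
two metrics of variable curvature. The last case would include the
conjecture of Burns and Katok.

The periods determine a cross ratio on the boundary of $\Gm$, and we
estimate it on small boxes in both geometries. First we use boxes along a
typical geodesic, with sides in the fastest directions of $M$. This forces
all Lyapunov exponents for the hyperbolic Liouville measure to coincide, and
provides a closed geodesic in $M$ with nearly equal multipliers. Along such
a geodesic the cross ratio satisfies an approximate linear recurrence, from
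which we read off the multipliers themselves. Homoclinic orbits carry this
information to all closed geodesics, and a theorem of Butler \cite{Bu}
finishes the proof.

\rmrk{Overview of the paper}Section~\ref{sect-cr} recalls the cross ratio of
a weight. Section~\ref{sect-var} gives an upper bound and the recurrence
theorem, both in variable curvature. The recurrence theorem needs a normal
form for the return map, and we postpone its proof to
Section~\ref{sect-nf}. Section~\ref{sect-hyp} treats hyperbolic space.
Sections \ref{sect-lyap} and \ref{sect-closed} compare the two geometries,
first along typical geodesics and then along closed ones.

\section{Weights and cross ratios}\label{sect-cr}

We write $M=\Gm\backslash X$, $M_0=\Gm\backslash\HH^n$ and $m=n-1$. The
manifolds are aspherical, so both have dimension $n$. The boundaries of $X$
and $\HH^n$ are identified with the Gromov boundary $\partial\Gm$. An element
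$\gm\neq1$ has an attracting fixed point $\gm^+$ and a repelling fixed point
$\gm^-$. The pairs $(\gm^-,\gm^+)$ are dense in
$\partial\Gm\times\partial\Gm$.

\rmrk{Asymptotic rays}Rays with a common end point approach each other
exponentially. This has the following consequence, for forward as well as
for backward rays.
\begin{itemize}
\item[(T)] Let two unit vectors at distance $\delta$ have the same end
point. Cut both rays off at a horosphere centered at this point. As the
horosphere shrinks, the difference of the integrals of $\ph$ over the two
rays converges. For $\delta\leq1$ the limit is $\oh(\delta)$.
\end{itemize}

\rmrk{Cross ratio}Choose a horosphere at each boundary point under
consideration. Let $I(\xi,\eta)$ be the integral of $\ph$ along the geodesic
from $\xi$ to $\eta$, between these horospheres. If $\{\xi,\xi'\}$ and
$\{\eta,\eta'\}$ are disjoint we put
\begin{equation}
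D(\xi,\xi';\eta,\eta')=\lim\bigl(I(\xi,\eta)-I(\xi,\eta')-I(\xi',\eta)
+I(\xi',\eta')\bigr),
\end{equation}
where the horospheres shrink to their centers. By (T) the limit exists and
is continuous. It is $\Gm$-invariant. It is additive in each pair, in the
sense that $D(\xi,\xi'';\cdot)=D(\xi,\xi';\cdot)+D(\xi',\xi'';\cdot)$. The
construction and the next lemma are well known; see \cite{Ot92} and
\cite{Ha97}.

\begin{lem}\label{lem-cr}
The periods of $\ph$ determine $D$. If $D=0$, then $\ph$ is degenerate.
\end{lem}
\begin{proof}
Let $\al,\bt\in\Gm$ have four distinct fixed points, and take points
$o_\al$, $o_\bt$ on their axes. We use the horospheres through
$\al^{\pm k}o_\al$ and $\bt^{\pm k}o_\bt$. The pieces of the two axes project
to the closed geodesics of $\al^{2k}$ and $\bt^{2k}$. The pieces from
$\al^-$ to $\bt^+$ and from $\bt^-$ to $\al^+$ together project to a closed
orbit with two exponentially small jumps. This is exponentially close to the
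closed geodesic of $\al^{2k}\bt^{2k}$. Hence
\[
D(\al^-,\bt^-;\al^+,\bt^+)=\lim_{k\to\infty}\bigl(\Pi_\ph(\al^{2k})
+\Pi_\ph(\bt^{2k})-\Pi_\ph(\al^{2k}\bt^{2k})\bigr).
\]
Density and continuity give the first statement.

Fix $o\in X$, and use the notation $I$ for rays as well. Put
\[
[\xi,\eta]=\lim\bigl(I(\xi,\eta)-I(\xi,o)-I(o,\eta)\bigr),\qquad
c(\gm,\eta)=\lim\bigl(I(\gm^{-1}o,\eta)-I(o,\eta)\bigr).
\]
Then $c(\gm_1\gm_2,\eta)=c(\gm_1,\gm_2\eta)+c(\gm_2,\eta)$, and
$c(\gm,\gm^+)=\Pi_\ph(\gm)$. The sum
$[\gm\xi,\gm\eta]-[\xi,\eta]+c(\gm,\eta)$ does not depend on $\eta$. If
$D=0$, we can write $[\xi,\eta]=b^-(\xi)+b^+(\eta)$. Then
$c(\gm,\eta)+b^+(\gm\eta)-b^+(\eta)$ does not depend on $\eta$, so it is a
homomorphism in $\gm$. The choice $\eta=\gm^+$ shows that it equals
$\Pi_\ph$.
\end{proof}

\rmrk{Standing assumptions}Let $D_0$ be the cross ratio of $\ph_0$. The
hypotheses of Theorem~\ref{thm-main} will be used only in the form
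\begin{equation}\label{DD}
D=D_0\neq0.
\end{equation}
This relation persists for subgroups of finite index, and constant curvature
is a local property. So we may assume that $M_0$ is oriented.

\section{Cross ratios in variable curvature}\label{sect-var}

\subsection{An upper bound}
Distances between tangent vectors are taken in $SX$.

\begin{prop}\label{prop-up}
Let $x$, $x_1$, $x_2$ be unit speed geodesics in $X$, from $\xi$ to $\eta$,
from $\xi'$ to $\eta$, and from $\xi$ to $\eta'$, respectively. Let $s(t)$
and $u(t)$ be the distances from $\dot x(t)$ to $\dot x_1(t)$ and to
$\dot x_2(t)$. Suppose that
\[
s,u\leq C\ \text{ and }\ su\leq\e\ \text{ on }[0,T],\qquad
s(T)\leq\e,\quad u(0)\leq\e.
\]
For sufficiently small $\e$ we have
$D(\xi,\xi';\eta,\eta')=\oh\bigl((T+1)\e\bigr)$, with constants depending
only on $M$, $\ph$ and $C$.
\end{prop}
\begin{proof}
Extend $\ph$ smoothly to $TM$. We use Fermi coordinates along $x$. On a tube
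of fixed radius the metric and $\ph$ have uniformly bounded derivatives in
these coordinates. Put $x_3=x_1+x_2-x$ on $[0,T]$. Every smooth function
$\Theta$ of position and velocity with bounded derivatives satisfies
\begin{equation}\label{mix}
\Theta(\dot x_3)-\Theta(\dot x_1)-\Theta(\dot x_2)+\Theta(\dot x)
=\oh(su)=\oh(\e).
\end{equation}
We apply this to the square of the speed and to the right hand side of the
geodesic equation. It follows that $x_3$ has speed $1+\oh(\e)$ and covariant
acceleration $\oh(\e)$. Its tangent vector is $\oh(\e)$-close to that of
$x_1$ at $t=0$, and to that of $x_2$ at $t=T$. So we can extend $x_3$ to a
$C^2$ curve on $\RR$ with the same bounds, equal to $x_1$ for $t\leq-1$ and
to $x_2$ for $t\geq T+1$.

Let $x_4$ be the geodesic from $\xi'$ to $\eta'$. The distance from $x_3(t)$
to $x_4$ tends to $0$ as $t\to\pm\infty$. Suppose that it has a maximum
$d>0$. At the maximum $x_3$ touches the tube of radius $d$ around $x_4$ from
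the inside. If the curvature of $X$ is at most $-a^2$, the principal
curvatures of this tube are at least $a\tanh(ad)$. Hence $d=\oh(\e)$. Since
the acceleration is $\oh(\e)$, the tangent vectors of $x_3$ are
$\oh(\e)$-close to those of $x_4$ at the nearest points. So the integrals of
$\ph$ over $x_3([0,T])$ and over the corresponding piece of $x_4$ differ by
$\oh((T+1)\e)$.

By \eqref{mix} with $\Theta=\ph$ the four finite pieces contribute
$\oh((T+1)\e)$ to $D$. The remaining eight rays fall into four pairs, each
with a common end point and with initial vectors at distance $\oh(\e)$. They
contribute $\oh(\e)$ by (T).
\end{proof}

\subsection{Recurrence along a closed geodesic}
For $\gm\neq1$ let $P(\gm)$ be the derivative of the geodesic flow of $M$
around $c_\gm$, restricted to the unstable space. Let
$e^{\ld_1(\gm)}\leq\dots\leq e^{\ld_m(\gm)}$ be the absolute values of its
eigenvalues. The flow is symplectic on a transversal, so the derivative on
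the stable space has the same characteristic polynomial as $P(\gm)^{-1}$.

\begin{thm}\label{thm-rec}{\rm Recurrence theorem.}
Suppose that $\ld_m(\gm)<2\ld_1(\gm)$, and let $\rho<2\ld_1(\gm)$. Let
$q(Z)=\sum_jq_jZ^j$ be the square of the characteristic polynomial of
$P(\gm)^{-1}$. There are neighborhoods $U^\pm$ of $\gm^\pm$ such that for
fixed $\xi,\xi'\in U^-$ and $\eta,\eta'\in U^+$
\[
\sum_jq_j\,D\bigl(\xi,\xi';\gm^{N+j}\eta,\gm^{N+j}\eta'\bigr)
=\oh(e^{-\rho N})\qquad(N\to\infty).
\]
\end{thm}
The proof is in Section~\ref{sect-nf}.

\section{Cross ratios on hyperbolic space}\label{sect-hyp}

\rmrk{Frames}We use the upper half-space model, with boundary
$\RR^m\cup\{\infty\}$. The group $G$ of orientation preserving isometries is
identified with the bundle of oriented frames. The unit element corresponds
to a frame at $(0,1)$ whose first vector points upwards. The geodesic of
$z\in G$ runs from $z(0)$ to $z(\infty)$.

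Put $\iota(x)=x/|x|^2$. Let $a_t$ be the dilation by $e^t$, let $n^s(v)$ be
the translation by $v\in\RR^m$, and let $n^u(w)=\iota\,n^s(w)\,\iota$. Then
\[
a_{-t}n^s(v)a_t=n^s(e^{-t}v),\qquad a_{-t}n^u(w)a_t=n^u(e^tw).
\]
The frame flow $z\mapsto za_t$ on $\Gm\backslash G$ is ergodic for the Haar
measure \cite{Mo}. We view $\ph_0$ as a function on $\Gm\backslash G$ that
is invariant under $\SO(m)$ on the right.

\rmrk{The mixed derivative}We define bilinear forms on $\RR^m$ by
\[
K(z)(v,w)=\partial_x\partial_y\,
\ph_0\bigl(z\,n^s(xv)\,n^u(yw)\bigr)\big|_{x=y=0},\qquad
\K_T(z)=\int_0^TK(za_t)\,dt.
\]
They satisfy $\K_T(zr)(v,w)=\K_T(z)(rv,rw)$ for $r\in\SO(m)$. This is a
version of the longitudinal cocycle of Foulon and Hasselblatt \cite{FH},
\cite{FFH}. We compare it with the following values of the cross ratio:
\begin{equation}
d_T(z;v,w)=D_0\bigl(z(0),z(v);\,z(\infty),za_T(\iota w)\bigr).
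\end{equation}

\begin{lem}\label{lem-K}
Uniformly for $z\in G$, for $v,w$ in a bounded set, and for large $T$,
\[
d_T(z;v,w)=e^{-T}\bigl(\K_T(z)(v,w)+\oh(1)\bigr).
\]
\end{lem}
\begin{proof}
The four geodesics are those of the frames
\[
z,\qquad z\,n^s(v),\qquad z\,n^u(e^{-T}w),\qquad z\,n^s(v)\,n^u(w'),
\]
where $w'=\iota\bigl(\iota(e^{-T}w)-v\bigr)=e^{-T}w+\oh(e^{-2T})$. At time
$0$ they form two pairs with common backward end points, at distance
$\oh(e^{-T})$. At time $T$ the same holds with forward end points. By (T)
the parts outside $[0,T]$ contribute $\oh(e^{-T})$.

For $0\leq t\leq T$ put $\Theta(x,y)=\ph_0(za_tn^s(x)n^u(y))$, and take
$x=e^{-t}v$, $y=e^{t-T}w$. Up to $\oh(e^{t-2T})$ the integrand at time $t$
is
\[
\Theta(x,y)-\Theta(x,0)-\Theta(0,y)+\Theta(0,0)
=e^{-T}\bigl(K(za_t)(v,w)+\oh(e^{-t}+e^{t-T})\bigr).
\]
Integration over $t$ gives the lemma.
\end{proof}

For many weights $\K$ is unbounded. If it is bounded, the cross ratio turns
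out to be smooth.

\begin{lem}\label{lem-B}
Suppose that $\K_T(z)$ is bounded, uniformly in $T$ and $z$. Then there is a
non-degenerate bilinear form $B$ on $\RR^m$ such that
\[
d_T(z;v,w)=e^{-T}\bigl(B(v,w)+o(1)\bigr)\qquad(T\to\infty),
\]
uniformly for $z\in G$ and for $v,w$ in a bounded set.
\end{lem}
\begin{proof}
Take local coordinates near two distinct boundary points. Each value
$D_0(\xi,\xi';\eta,\eta')$ with $\xi'$ near $\xi$ and $\eta'$ near $\eta$ has
the form $d_T(z;v,w)$, with $|v|=|w|=1$ and $e^{-T}$ comparable to
$|\xi-\xi'|\,|\eta-\eta'|$. By Lemma~\ref{lem-K} it is
$\oh(|\xi-\xi'|\,|\eta-\eta'|)$. So the mixed derivative $d_\xi d_\eta D_0$,
taken in the sense of distributions, is a locally bounded measurable field
of bilinear forms on $T_\xi\times T_\eta$. It does not depend on $\xi'$ and
$\eta'$, and it is $\Gm$-invariant.

In the coordinates $x\mapsto z(x)$ and $y\mapsto z(\iota y)$ this field gives
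a function from $\Gm\backslash G$ to the bilinear forms on $\RR^m$. The
element $a_t$ scales $x$ and $y$ by inverse factors, so the function is
invariant under the frame flow. Hence it is almost everywhere equal to a
constant form $B$, which is $\SO(m)$-invariant. The field is therefore
smooth and $G$-invariant, and $D_0$ is obtained from it by integration over
products of disjoint arcs. The formula follows from
$d_T(z;v,w)=d_0(za_{T/2};e^{-T/2}v,e^{-T/2}w)$.

Since $m\geq2$, any two disjoint pairs of boundary points can be joined by
disjoint arcs. So $B=0$ would imply $D_0=0$. The group $\SO(m)$ acts
irreducibly on $\RR^m$, hence $B$ is non-degenerate.
\end{proof}

The next lemma is a form of Liv\v sic's regularity argument.

\begin{lem}\label{lem-ret}
Let $\B\subset\Gm\backslash G$ be a compact set of positive measure. If
$\K_T(z)$ is bounded on the set of $(z,T)$ with $z\in\B$ and $za_T\in\B$,
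then it is bounded for all $z$ and $T$.
\end{lem}
\begin{proof}
Let $k_T$ be a matrix entry of $\K_T$, and put
$F(z)=\sup\{k_T(z):T\in\RR,\ za_T\in\B\}$. By ergodicity $F$ is finite almost
everywhere, and $k_T(z)=F(z)-F(za_T)$. For $v\in\RR^m$ we have
\[
F(zn^s(v))-F(z)=k_T(zn^s(v))-k_T(z)+F\bigl(za_Tn^s(e^{-T}v)\bigr)-F(za_T).
\]
The first difference on the right is $\oh(|v|)$, uniformly in $T\geq0$. The
second tends to $0$ in measure as $T\to\infty$. So
$F(zn^s(v))-F(z)=\oh(|v|)$ for almost all $z$. The limit $T\to-\infty$ gives
the same for $n^u$.

These two subgroups generate $G$. By Baire's theorem all elements of a given
compact subset of $G$ are products of boundedly many bounded elements of
them. Since $\Gm\backslash G$ is compact, Fubini's theorem shows that $F$ is
essentially bounded. So $k_T$ is bounded almost everywhere, and by
continuity everywhere.
\end{proof}

\section{Lyapunov exponents}\label{sect-lyap}

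\rmrk{The derivative cocycle}There is an orbit equivalence
$\Psi:SM_0\to SM$ whose lift preserves the end points of geodesics
\cite{Gr}. It can be taken H\"older continuous, and the unstable bundle of
$M$ is H\"older continuous \cite[\S19.1]{KH}. We apply $\Psi$ to frames via
their first vector. The vector $\Psi(za_t)$ is the image of $\Psi(z)$ under
the geodesic flow of $M$ during a time $\tau(z,t)$. Let $\A_t(z)$ be the
derivative of this map on the unstable space. So $\A$ is a H\"older linear
cocycle of rank $m$ over the hyperbolic geodesic flow. Its value around the
closed geodesic of $\gm$ is $P(\gm)$.

Let $\chi_1\leq\dots\leq\chi_m$ be the Lyapunov exponents of $\A$ for the
Liouville measure of $M_0$. After the change of time, $\Psi$ carries this
measure to an ergodic invariant probability measure $\mu$ on $SM$. If
$\bar\tau$ is the mean of $\tau(\cdot,1)$, the non-zero exponents of $\mu$
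are $\pm\chi_i/\bar\tau$. Its entropy is $m/\bar\tau$ by Abramov's formula
\cite{Ab}. Ruelle's inequality \cite{Ru78} bounds the entropy by the sum of
the positive exponents, so
\begin{equation}\label{ruelle}
\chi_1+\dots+\chi_m\geq m.
\end{equation}

\begin{prop}\label{prop-lyap}
We have $\chi_1=\dots=\chi_m=1$.
\end{prop}
\begin{proof}
By \eqref{ruelle} it suffices to show that $\chi_m\leq1$. Suppose that there
is $\chi$ with $1<\chi<\chi_m$.

\rmrk{Fast vectors}Let $x_z$ be the geodesic in $X$ with initial vector
$\Psi(z)$. Consider the geodesic in $X$ from $z(v)$ to $z(\infty)$,
parametrized so as to be asymptotic to $x_z$. We call $v\in\RR^m$
\emph{forward $C$-fast} at $z$ if, for all $t\geq0$, the tangent vectors of
the two geodesics at time $\tau(z,t)$ have distance at most $Ce^{-\chi t}$.
We define \emph{backward $C$-fast} vectors $w$ in the same way, with the
geodesic from $z(0)$ to $z(\iota w)$ and the bound $Ce^{\chi t}$ for
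$t\leq0$.

By the stable manifold theorem in \cite{Ru79}, the points whose orbits
approach that of a $\mu$-typical point at the fastest rate $\chi_m/\bar\tau$
form a manifold of positive dimension. So for almost all $z$ the span $V(z)$
of the vectors that are forward $C$-fast for some $C$ is non-zero. It
depends measurably on $z\in\Gm\backslash G$, and
\[
V(za_t)=V(z),\qquad V(zr)=r^{-1}V(z)\quad(r\in\SO(m)).
\]
By ergodicity it is almost everywhere a constant $\SO(m)$-invariant
subspace, hence equal to $\RR^m$. The same holds in the backward direction.

So there are a constant $C$ and a compact set $\B$ of positive measure with
the following property. At each $z\in\B$ there are a basis of forward
$C$-fast vectors and a basis of backward $C$-fast vectors, with norms at
most $C$ and determinants at least $1/C$ in absolute value.

\rmrk{Comparison}Let $z\in\B$ and $za_T\in\B$, with $T$ large. Take the
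forward basis $(v_i)$ at $z$ and the backward basis $(w_j)$ at $za_T$. We
apply Proposition~\ref{prop-up} on the interval $[0,\tau(z,T)]$. At time
$\tau(z,t)$ we have $s\leq Ce^{-\chi t}$ and $u\leq Ce^{-\chi(T-t)}$. So we
can take $\e=\oh(e^{-\chi T})$. With \eqref{DD} this gives
\begin{equation}\label{small}
d_T(z;v_i,w_j)=\oh(Te^{-\chi T})=o(e^{-T})\qquad\text{for all }i,j.
\end{equation}
Lemma~\ref{lem-K} shows that $\K_T(z)$ is bounded for these $(z,T)$. By
Lemma~\ref{lem-ret} it is bounded everywhere, so Lemma~\ref{lem-B} applies.
Now \eqref{small} says that $B(v_i,w_j)\to0$ along returns to $\B$ with
$T\to\infty$. The bases stay in a compact set of bases, so $B=0$. This
contradicts Lemma~\ref{lem-B}.
\end{proof}

\section{Closed geodesics and homoclinic orbits}\label{sect-closed}

\subsection{Eigenvalues}
Let $\ell(\gm)$ be the hyperbolic translation length of $\gm$, and let
$P_0(\gm)$ be the analogue of $P(\gm)$ for $M_0$. In coordinates in which
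$\gm(x)=e^{\ell(\gm)}Rx$ with $R\in\SO(m)$ we have
$P_0(\gm)=e^{\ell(\gm)}R^{-1}$ and $\iota\circ\gm=P_0(\gm)^{-1}\circ\iota$.
We call $\gm$ \emph{bunched} if
\[
\ld_m(\gm)<2\ld_1(\gm)\qquad\text{and}\qquad\ell(\gm)<2\ld_1(\gm).
\]

\begin{prop}\label{prop-eig}
If $\gm$ is bunched, every eigenvalue of $P_0(\gm)$ is an eigenvalue of
$P(\gm)$.
\end{prop}
\begin{proof}
We use the coordinates just mentioned, and omit $\gm$ from the notations
$\ell$ and $P_0$. Take $q$ and $U^\pm$ as in Theorem~\ref{thm-rec}, for some
$\rho>\ell$. We have to show that $q(P_0^{-1})=0$. Suppose that this is not
so. Then there is $\eta\in U^+$ for which $w_0=q(P_0^{-1})\iota\eta$ is
non-zero. The vectors $w_N=e^{N\ell}P_0^{-N}w_0$ have a subsequence that
converges to $w_0$.

Almost every frame $z$ has a backward orbit that accumulates at all points
of $\Gm\backslash G$. This property depends only on the end point $z(0)$. So
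we can fix $\xi\in U^-$ such that $z_\xi=n^s(\xi)$ has it.

Let $|v|\leq1$, and let $T$ be so large that $\xi+e^{-T}v\in U^-$ for all
such $v$. We have
\[
D_0\bigl(\xi,\xi+e^{-T}v;\infty,\gm^{N+j}\eta\bigr)
=d_{T+N\ell}\bigl(z_\xi a_{-T};v,w_{N,j}\bigr),
\]
where
\[
w_{N,j}=e^{N\ell}\iota(\gm^{N+j}\eta-\xi)
=e^{N\ell}P_0^{-N-j}\iota\eta+\oh(e^{-N\ell}).
\]
These vectors are bounded, and $\sum_jq_jw_{N,j}=w_N+\oh(e^{-N\ell})$.
Theorem~\ref{thm-rec} and \eqref{DD} give, for fixed $T$ and $v$,
\begin{equation}\label{qd}
\sum_jq_j\,d_{T+N\ell}\bigl(z_\xi a_{-T};v,w_{N,j}\bigr)=o(e^{-N\ell})
\qquad(N\to\infty).
\end{equation}
Insertion of Lemma~\ref{lem-K} shows that
\[
\Bigl|\int_{-T}^{N\ell}K(z_\xi a_t)(v,w_N)\,dt\Bigr|\leq C
\qquad\text{for }N\geq N(T,v),
\]
with $C$ independent of $T$ and $v$. We subtract the integrals for two
values $T$ and $T'$, and let $w_N$ tend to $w_0$. Then
\[
\Bigl|\int_{-T}^{-T'}K(z_\xi a_t)(v,w_0)\,dt\Bigr|\leq2C
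\qquad\text{for all large }T,T'.
\]
By the choice of $\xi$ we have $|\K_t(z)(v,w_0)|\leq2C$ for all $z$ and $t$.
The group $\SO(m)$ is transitive on spheres, so $\K$ is bounded.

Now we insert Lemma~\ref{lem-B} into \eqref{qd}, and obtain $B(v,w_N)\to0$.
Hence $B(v,w_0)=0$ for all $v$, which contradicts the non-degeneracy of $B$.
\end{proof}

\subsection{A conformal closed geodesic}
We identify nearby fibres of the unstable bundle in a H\"older continuous
way. Let $\vartheta>0$ be a H\"older exponent of $\A$. We use the standard
comparison of a linear cocycle along asymptotic orbits; see for instance
\cite{Ka}.

\begin{itemize}
\item[(C)] Let $0\leq2\e<\vartheta$. Suppose that for $0\leq t\leq T$ we have
$\|(e^{-t}\A_t(z))^{\pm1}\|\leq Ce^{\e t}$, and that the first vectors of
$za_t$ and $z'a_t$ have distance at most $Ce^{-t}$. Then
$\A_T(z')=\A_T(z)\,U_T$, with $U_T^{\pm1}$ bounded in terms of $C$ and $\e$.
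If the hypotheses hold for all $T$, then $U_T$ converges as $T\to\infty$.
The same is true in negative time.
\end{itemize}
Indeed, $U_T$ is a product of invertible factors
$\A_k(z)^{-1}\bigl(1+\oh(e^{-\vartheta k})\bigr)\A_k(z)$, and these are
$1+\oh(e^{(2\e-\vartheta)k})$.

\begin{lem}\label{lem-good}
There is $\gm\neq1$ such that $P(\gm)$ and $P_0(\gm)$ have the same $m$
distinct eigenvalues.
\end{lem}
\begin{proof}
Fix $0<\e<\min(\vartheta/2,1/4)$. By Proposition~\ref{prop-lyap} and the
theorem of Oseledets there is $C$ such that the set $Y$ of
$z\in\Gm\backslash G$ with
\[
\|(e^{-t}\A_t(z))^{\pm1}\|\leq Ce^{\e|t|}\qquad\text{for all }t\in\RR
\]
has positive measure. It is invariant under $\SO(m)$. Take $r_0\in\SO(m)$
with distinct eigenvalues, and a small open set $U$ that meets $Y$ in a set
of positive measure. By ergodicity there are arbitrarily large $T$ and
points $z\in U\cap Y$ with $za_T\in Ur_0\cap Y$.

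The closing lemma gives $\gm$ with $\ell(\gm)=T+\oh(1)$. Its rotation part
is conjugate to an element near $r_0^{-1}$, so $P_0(\gm)$ has distinct
eigenvalues. Up to a bounded shift of time the closed geodesic is at
distance $\oh(e^{-t}+e^{t-T})$ from the geodesic of $z$ at time $t\in[0,T]$.
We apply (C) to the first half starting from $z$, and to the second half
backwards from $za_T$. This gives
$\|(e^{-T}P(\gm))^{\pm1}\|=\oh(e^{\e T})$. So $\gm$ is bunched for large $T$,
and Proposition~\ref{prop-eig} applies.
\end{proof}

\subsection{Homoclinic orbits}
We fix $\gm$ as in the lemma, with $\gm^-=0$ and $\gm^+=\infty$, and write
$P$, $P_0$, $\ell$ for $P(\gm)$, $P_0(\gm)$, $\ell(\gm)$. All positive and
negative powers of $e^{-\ell}P$ and $e^{-\ell}P_0$ are bounded. We use a
construction of Parry \cite{Pa}, in a way similar to Ceki\'c and Lefeuvre
\cite{CL}.

Let $\Sigma$ be a small transversal to the flow in $S\HH^n$ at the first
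vector of the unit frame. We trivialize the bundle of $\A$ over $\Sigma$,
and hence over its $\Gm$-translates. For $\al\in\Gm$ we have
$\al(\infty)\neq0$, since $\Gm$ is discrete and torsion free. For large $k$
the geodesic from $0$ to $\al(\infty)$ crosses $\gm^{-k}\Sigma$ and
$\al\gm^k\Sigma$. Let $T_k(\al)$ be the value of $\A$ between these
crossings. By (C) there is an invertible limit
\[
H(\al)=\lim_{k\to\infty}P^{-k}\,T_k(\al)\,P^{-k}.
\]
We define $H_0(\al)$ in the same way with the unstable derivative of the
hyperbolic flow. It is explicit. If $\al=n^u(w)\,a_t\,r\,n^s(v)$ is the
Bruhat decomposition, then $H_0(\al)=e^tr^{-1}$. The element $r$ is a
rational function of $\al$ that maps the open cell onto $\SO(m)$. By Borel's
density theorem the rotation parts of the $H_0(\al)$ with $\al\in\Gm$ are
Zariski dense in $\SO(m)$.

\begin{prop}\label{prop-hom}
There is a Euclidean norm for which all $H(\al)$, $\al\in\Gm$, are
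similarities.
\end{prop}
\begin{proof}
Let $\al_1,\dots,\al_p\in\Gm$, and put
\[
H=H(\al_p)\cdots H(\al_1),\qquad H_0=H_0(\al_p)\cdots H_0(\al_1).
\]
We let $k$ tend to infinity in such a way that $(e^{-\ell}P)^k$ and
$(e^{-\ell}P_0)^k$ tend to $1$. Consider
\[
\delta_k=(\gm^k\al_1\gm^k)\cdots(\gm^k\al_p\gm^k).
\]
The $p$ segments that define the $T_k(\al_i)$ form a closed orbit with jumps
of size $\oh(e^{-k\ell})$. The closed geodesic of $\delta_k$ stays within
$\oh(e^{-k\ell})$ of it. The segments have length $\oh(k)$, and along them
the maps $(e^{-t}\A_t)^{\pm1}$ are bounded, by (C). So in the trivialization
over $\Sigma$
\[
e^{-2kp\ell}P(\delta_k)\to H,\qquad e^{-2kp\ell}P_0(\delta_k)\to H_0.
\]
In particular all $\ld_i(\delta_k)$ and $\ell(\delta_k)$ are
$2kp\ell+\oh(1)$, and $\delta_k$ is bunched for large $k$. By
Proposition~\ref{prop-eig} every eigenvalue of $H_0$ is an eigenvalue of
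$H$. Since $H_0$ is semisimple, it is annihilated by the characteristic
polynomial of $H$.

This is a polynomial identity in $(H,H_0)$. It holds on the Zariski closure
$Z$ of the semigroup of these pairs in $\mathrm{GL}_m(\CC)^2$, which is an
algebraic group. The second projection maps $Z$ onto the quotient of
$\SO(m,\CC)$ by its scalar matrices. This quotient is connected, so every
component of $Z$ maps onto it. Hence the pairs for which $H_0$ has distinct
eigenvalues are dense in every component. For these pairs the identity
implies $\operatorname{tr}H=\operatorname{tr}H_0$. So the traces agree on
all of $Z$.

We now have two real representations of the free semigroup on the set $\Gm$
with the same character. The representation given by $H_0$ is irreducible.
Representations in characteristic zero with the same character have the same
composition factors. So the two representations are conjugate, and the
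proposition follows.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm-main}]
We show that $\ld_1(\bt)=\ld_m(\bt)$ for all $\bt\neq1$. This is known if
$\bt$ has the same axis as $\gm$. Otherwise $\bt$ and $\gm$ have no fixed
point in common.

Put $o=(0,1)\in\HH^n$. The geodesic from $0$ to $\bt^j(\infty)$ passes $o$
and $\bt^jo$ at a distance that is bounded as $j\to\infty$. Let $\A^{(j)}$ be
the value of $\A$ on the segment between these two passages. The two
remaining rays converge exponentially, uniformly in $j$, to the axis of
$\gm$ and to its image under $\bt^j$. By (C) the maps $H(\bt^j)$ and
$\A^{(j)}$ differ on both sides by factors that are bounded together with
their inverses. Proposition~\ref{prop-hom} shows that
\begin{equation}\label{dist}
\|\A^{(j)}\|\;\|(\A^{(j)})^{-1}\|=\oh(1).
\end{equation}

On the other hand, the segment follows the axis of $\bt$ for $j$ periods, at
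a distance that decays exponentially away from its ends. Up to bounded
factors, $\A^{(j)}$ is a product of $j$ matrices, all but boundedly many of
which lie in any prescribed neighborhood of $P(\bt)$. Let $\e>0$. Matrices
sufficiently near $P(\bt)$ preserve a cone around the sum of the generalized
eigenspaces of largest modulus, and in a suitable norm they expand its
vectors by at least $e^{\ld_m(\bt)-\e}$. The same argument applies to the
inverses. So the left hand side of \eqref{dist} is at least a positive
constant times $e^{j(\ld_m(\bt)-\ld_1(\bt)-2\e)}$. Hence
$\ld_m(\bt)=\ld_1(\bt)$.

Butler \cite{Bu} has shown that a closed negatively curved manifold of
dimension at least $3$ has constant curvature if every periodic orbit of its
geodesic flow has only one Lyapunov exponent on the unstable bundle. So $M$
has constant curvature. Mostow's rigidity theorem provides the homothety.
\end{proof}

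\begin{proof}[Proof of Corollary~\ref{cor}]
On a closed negatively curved manifold a function with vanishing periods is
zero, and a one-form with vanishing periods is exact \cite{CS}. The periods
of $f_0$ are invariant under $\gm\mapsto\gm^{-1}$. If they formed a
homomorphism they would vanish, and $f_0$ would be zero. If the periods of
$\theta_0$ formed a homomorphism they would be those of a closed form, and
$\theta_0$ would be closed. So Theorem~\ref{thm-main} applies in both cases.
Finally $f-c\,f_0\circ F$ and $\theta-F^*\theta_0$ have vanishing periods.
\end{proof}

\section{Return map and normal form}\label{sect-nf}

This section contains the proof of Theorem~\ref{thm-rec}. It takes place in
$X$ and does not use the hyperbolic metric. We write $\ld_i=\ld_i(\gm)$, and
fix $\nu>0$ with $\rho<2\nu<2\ld_1$.

Let $\Sigma\subset SX$ be a small smooth transversal to the flow at a vector
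tangent to the axis of $\gm$. The flow maps a neighborhood of this vector in
$\Sigma$ to $\gm\Sigma$. Composition with $\gm^{-1}$ gives the return map
$f$. Let $\psi(z)$ be the integral of $\ph$ along the orbit from $z\in\Sigma$
to $\gm\Sigma$, minus $\Pi_\ph(\gm)$. The derivative of $f$ at the fixed
point has an unstable part $P$ and a stable part $S$.

The next lemma is a classical type of normal form near a saddle point. We
give the proof since we need it together with the function $\psi$.

\begin{lem}\label{lem-nf}
There are smooth coordinates $(x,y)\in\RR^m\times\RR^m$ on $\Sigma$, a
smooth function $h$, and a bilinear form $Q$ such that near the origin
\begin{align}
\label{nf1}
f(x,y)&=\bigl(Px+\oh(|x|^2|y|),\;Sy+\oh(|x|\,|y|^2)\bigr),\\
\label{nf2}
\psi&=Q(x,y)+h\circ f-h+\oh(|x|^2|y|^2).
\end{align}
\end{lem}
\begin{proof}
We take the unstable and the stable manifold as the axes $y=0$ and $x=0$.
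Since $\ld_m<2\ld_1$, the restrictions of $f$ to the axes have no
resonances. They can be linearized smoothly \cite{St}. Then
\[
f(x,y)=\bigl(P_yx+\oh(|x|^2|y|),\;S_xy+\oh(|x|\,|y|^2)\bigr),
\]
with smooth matrix functions $P_y$ and $S_x$ that are equal to $P$ and $S$
at the origin. Put
\[
E(y)=\lim_kP^{-k}P_{S^{k-1}y}\cdots P_{Sy}P_y,\qquad
E'(x)=\lim_kS^k\bigl(S_{P^{-1}x}\cdots S_{P^{-k}x}\bigr)^{-1}.
\]
Consecutive terms differ by factors $1+\oh(e^{(\ld_m-2\ld_1+\e)k})$, for each
$\e>0$, and the same estimate holds for all derivatives. So $E$ and $E'$ are
smooth and invertible near $0$. They satisfy $E(Sy)P_y=PE(y)$ and
$E'(Px)S_x=SE'(x)$. In the coordinates $(E(y)x,E'(x)y)$ we have \eqref{nf1}.

Next put
\[
h_0(x,y)=\sum_{k\geq1}\psi(P^{-k}x,0)-\sum_{k\geq0}\psi(0,S^ky).
\]
The function $\psi-h_0\circ f+h_0$ vanishes on both axes. So it has the form
\[
Q(x,y)+\psi_1(y)\,x+\psi_2(x)\,y+\oh(|x|^2|y|^2),
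\]
with smooth covector valued functions $\psi_1(y)=\oh(|y|^2)$ and
$\psi_2(x)=\oh(|x|^2)$. Again since $\ld_m<2\ld_1$, the series
\[
h_1(x,y)=-\sum_{k\geq0}\psi_1(S^ky)\,P^kx
+\sum_{k\geq1}\psi_2(P^{-k}x)\,S^{-k}y
\]
converge with all their derivatives. By \eqref{nf1} we have
$h_1\circ f-h_1=\psi_1(y)x+\psi_2(x)y+\oh(|x|^2|y|^2)$. We take $h=h_0+h_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-rec}]
Let $\xi$ be near $\gm^-$ and $\eta$ near $\gm^+$. The geodesic from $\xi$ to
$\gm^N\eta$ passes near the base points of $\Sigma$ and $\gm^N\Sigma$,
uniformly in $N$. By convexity it stays near the axis in between. So it
crosses $\gm^k\Sigma$ at $\gm^kz_k$ for $0\leq k\leq N$, where the points
$z_k=(x_k,y_k)$ form an orbit of $f$ in a small neighborhood of the origin.

\rmrk{The orbit}The vectors in $\Sigma$ with backward end point $\xi$ form a
smooth graph $y=Y_\xi(x)$. Those with forward end point $\eta$ form a smooth
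graph $x=X_\eta(y)$. Put $s=Y_\xi(0)$ and $u=X_\eta(0)$. If the neighborhood
is small enough, \eqref{nf1} implies $x_k=\oh(e^{-\nu(N-k)})$ and
$y_k=\oh(e^{-\nu k})$. Hence $y_0=s+\oh(e^{-\nu N})$ and
$x_N=u+\oh(e^{-\nu N})$. We insert these bounds into \eqref{nf1}, and sum
the errors forwards for $y$ and backwards for $x$. This gives
\begin{equation}\label{orb}
y_k=S^ks+\oh(Ne^{-\nu(N+k)}),\qquad
x_k=P^{k-N}u+\oh(Ne^{-\nu(2N-k)}).
\end{equation}

\rmrk{The integral}Let $F_\xi(x)$ be the difference, in the sense of (T), of
the integrals of $\ph$ over the backward rays of $(x,Y_\xi(x))$ and of
$(0,s)$. Let $\tilde F_\eta(y)$ be the corresponding difference for the
forward rays of $(X_\eta(y),y)$ and $(u,0)$. These functions are smooth,
since all derivatives of the backward flow along a strong unstable leaf
decay exponentially, and similarly for stable leaves; see \cite{LMM}.

Up to terms that do not depend on $\xi$ or do not depend on $\eta$, the
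limit of $I(\xi,\gm^N\eta)$ is
\[
F_\xi(x_0)+\sum_{k=0}^{N-1}\psi(z_k)+\tilde F_\eta(y_N).
\]
Such terms drop out of the cross ratio. We insert \eqref{nf2}. The
coboundary telescopes to $h(z_N)-h(z_0)$, which we add to the two end terms.
We expand the end terms to first order at $x_0=0$ and $y_N=0$, and use
\eqref{orb}. After omitting the terms of order zero we are left with
\[
L_\xi\,P^{-N}u+\tilde L_\eta\,S^Ns
+\sum_{k=0}^{N-1}Q(P^{k-N}u,S^ks)+\oh(N^2e^{-2\nu N}),
\]
for linear forms $L_\xi$ and $\tilde L_\eta$ that do not depend on $N$.

\rmrk{The recurrence}The main term is a matrix coefficient of the $N$-th
power of the map
\[
(u,L)\longmapsto\bigl(P^{-1}u,\;L\circ S+Q(P^{-1}u,\cdot)\bigr)
\]
on $\RR^m\times(\RR^m)^*$. This map is block triangular, and both diagonal
blocks have the characteristic polynomial of $P^{-1}$. So it is annihilated
by $q$, and the main term satisfies the recurrence exactly. The cross ratio
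is a signed sum of four such expressions, and $2\nu>\rho$.
\end{proof}

\end{document}
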